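\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zly}{Z^{\mathrm{ly}}}

\title{The Sharp Zero-Free Threshold for Hypergraph Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the complex zeros of the independence polynomial of $k$-uniform hypergraphs of maximum degree $\Delta$. Liu, Wang, Yin and Yu proved that there are no zeros near $[0,1]$ when $\Delta$ is at most a small multiple of $2^{k/2}/k^2$. We prove this for all $\Delta\le(\ee-o(1))2^{k/2}$. For even $k$ the constant $\ee$ is optimal. The same holds at every fixed fugacity $\lambda$, with $1+1/\lambda$ in place of $2$, and the zero-free region covers Lee-Yang and Fisher zeros simultaneously.

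As a consequence, hypergraph independent sets can be approximately counted in deterministic polynomial time for $\Delta\le(\ee-o(1))2^{k/2}$. For even $k$ this meets the known hardness bound, so the computational phase transition is at $(\ee+o(1))2^{k/2}$. Previously its location was known only up to a constant factor, even for randomized algorithms.

The proof runs a Weitz-type recursion although strong spatial mixing fails. Each small edge created by the recursion is paid for by deleting a few nearby original edges, and this confines the recursion to a fixed class of instances.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Lee and Yang~\cite{LY52}, the absence of a phase transition has been expressed as the absence of complex zeros of a partition function near the real axis. Zero-free regions also give deterministic counting algorithms, by Barvinok's interpolation method~\cite{Bar16,PR17}. For the hard-core model on graphs of maximum degree $\Delta$, the algebraic and the computational transitions occur at the same point,
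\[
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}=\frac{\ee+o(1)}{\Delta}.
\]
Below $\lambda_c(\Delta)$ there is an FPTAS~\cite{Wei06} and a zero-free neighborhood~\cite{PR19}. Zeros accumulate at $\lambda_c(\Delta)$~\cite{PR19}, and approximation is hard above it~\cite{SS14}. The positive results rest on a recursion that stays inside the class of bounded-degree graphs. For interactions of higher order the recursion leaves the class it starts from, and much less is known.

\subsection{Hypergraph independence polynomial}
Let $\cH_{k,\Delta}$ be the class of $k$-uniform hypergraphs of maximum degree at most $\Delta$. For $H=(V,\cE)$, vertex weights $\bm\lambda\in\mathbb C^V$ and edge weights $\bm\beta\in\mathbb C^{\cE}$, put
\[
Z_H(\bm\lambda,\bm\beta)=\sum_{S\subseteq V}\ \prod_{v\in S}\lambda_v\prod_{e\in\cE:\,e\subseteq S}\beta_e .
\]
The \emph{independence polynomial} is $\Zly_H(\bm\lambda)=Z_H(\bm\lambda,\bm0)$. Zeros in $\bm\lambda$ are called \emph{Lee-Yang zeros}, and zeros in $\bm\beta$ are called \emph{Fisher zeros}. We write $\cD_\eps(t)$ for the set of complex numbers at distance at most $\eps$ from $[0,t]$.

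Consider first the problem of approximating $\Zly_H(1)$, the number of independent sets. Bez\'akov\'a, Galanis, Goldberg, Guo and \v Stefankovi\v c~\cite{BGGGS19} proved hardness for $\Delta\ge5\cdot2^{k/2}$. For large even $k$ their reduction works from $(\ee+o(1))2^{k/2}$ on. Hermon, Sly and Zhang~\cite{HSZ19} proved that the Glauber dynamics mixes rapidly for $\Delta\le c\,2^{k/2}$, for some absolute constant $c>0$. Deterministic algorithms have lost polynomial factors in $k$. The one in~\cite{FGWWY23} loses $k^2$. The recent counting local lemma of Liu, Wang, Yin, Zhang and Zhou~\cite{LWYZZ26} (see also~\cite{JMP26}) applies to general constraint satisfaction problems, and here it reaches $\Delta\approx 2^{k/2}/(2\sqrt{\ee}\,k)$.

For zeros, the general regions of~\cite{GMPST24,BB25} are essentially those of graphs and do not grow with $k$. The closest work to ours is that of Liu, Wang, Yin and Yu~\cite{LWYY25}, who analyzed a Markov chain with complex transition weights. They showed that $\Zly_H$ has no zero in $\cD_\eps(\lambda)^V$ if
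\begin{equation}\label{eq:old}
\Delta\left(\frac{\lambda+\eps}{1+\lambda-\eps}\right)^{k/2}<\frac1{2\sqrt2\,\ee k^2}
\qquad\text{and}\qquad \eps<\frac1{9k^5\Delta^2},
\end{equation}
and they proved a similar statement for Fisher zeros. Zero-free regions for hypergraph colorings were later obtained in~\cite{LY26}. To our knowledge, \eqref{eq:old} is the best zero-freeness result for independent sets when $k$ is large.

\subsection{Our contributions}
We replace the right-hand side $1/(2\sqrt2\,\ee k^2)$ by any constant smaller than $\ee$.

\begin{theorem}[Lee-Yang and Fisher zeros]\label{thm:main}
For every $c\in(0,\ee)$ there is $\Delta_0$ with the following property. Let $k\ge2$, $\Delta\ge\max\{\Delta_0,k^{250}\}$ and $\eps=\Delta^{-3/2}$. Let $\lambda>0$ satisfy
\begin{equation}\label{eq:main}
\Delta\left(\frac{\lambda}{1+\lambda}\right)^{k/2}\le c .
\end{equation}
Then $Z_H(\bm\lambda,\bm\beta)\ne0$ for all $H=(V,\cE)\in\cH_{k,\Delta}$, all $\bm\lambda\in\cD_\eps(\lambda)^V$ and all $\bm\beta\in\cD_\eps(1)^{\cE}$.
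\end{theorem}

Since $\Delta$ is only an upper bound on the degrees, the requirement that it be large costs nothing when $\lambda$ is fixed and $k$ is large. The next statement follows from~\cite{PR19} and the construction of~\cite{BGGGS19}. It shows that, for every even $k$, Theorem~\ref{thm:main} is false for every $c>\ee$.

\begin{theorem}[Optimality]\label{thm:opt}
Let $k\ge2$ and $\Delta\ge3$, and let $\lambda>0$ satisfy
\[
\left(\frac{\lambda}{1+\lambda}\right)^{\lceil k/2\rceil}\ge\frac{\lambda_c(\Delta)}{1+\lambda_c(\Delta)}=\frac{\ee+o(1)}{\Delta}.
\]
Then for every $\eps>0$ there is $H=(V,\cE)\in\cH_{k,\Delta}$ such that $\Zly_H$ has a zero in $\cD_\eps(\lambda)^V$. For even $k$ the zero can be chosen with all coordinates equal.
\end{theorem}

For even $k$, the algebraic and computational transitions therefore agree asymptotically.

\begin{corollary}[The sharp threshold]\label{cor:threshold}
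Fix a rational $\lambda>0$ and $\eta\in(0,1)$. The following hold for every sufficiently large fixed $k$.
\begin{enumerate}
\item If $\Delta\le(\ee-\eta)(1+1/\lambda)^{k/2}$, then some complex neighborhood of $[0,\lambda]$ contains no zero of $\Zly_H$ for any $H\in\cH_{k,\Delta}$, and there is an FPTAS for $\Zly_H(\lambda)$ on $\cH_{k,\Delta}$.
\item If $k$ is even and $\Delta\ge(\ee+\eta)(1+1/\lambda)^{k/2}$, then there is no such neighborhood, and there is no FPRAS unless $\mathbf{NP}=\mathbf{RP}$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} is asymptotic. A much shorter argument improves~\eqref{eq:old} by a factor of more than $3k$ for all parameters, which brings zero-freeness to the scale of the counting local lemma. Its proof is in Appendix~\ref{app}.

\begin{theorem}[All degrees]\label{thm:all}
Let $k,\Delta\ge2$, $\lambda\ge0$ and $0<\eps\le1/(3k^2\Delta^2)$. If
\[
\Delta\left(\frac{\lambda+\eps}{1+\lambda-\eps}\right)^{k/2}\le\frac1{\sqrt6\,k},
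\]
then $\Zly_H$ has no zero in $\cD_\eps(\lambda)^V$ for any $H=(V,\cE)\in\cH_{k,\Delta}$.
\end{theorem}

\begin{remark}[what is left open]
For odd $k$, Theorems~\ref{thm:main} and~\ref{thm:opt} differ by a factor $\sqrt{1+1/\lambda}$ in $\Delta$, which is $\sqrt2$ at $\lambda=1$. We do not determine the threshold in that case. We have not tried to optimize the exponent $250$.
\end{remark}

\subsection{Technical overview}

\subsubsection{Where the constant $\ee$ comes from}
As in~\cite{LWYY25}, we add edges one at a time and control complex marginal measures. Let $\mu(S)$ be the measure of the event that all of $S$ is occupied. If $S$ is pinned to be occupied, each edge $e$ meeting $S$ shrinks to $e\setminus S$. Adding the shrunken edges one by one, as in Weitz's recursion~\cite{Wei06}, gives roughly
\[
\mu(S)\approx\left(\frac{\lambda}{1+\lambda}\right)^{|S|}\exp\Big(-\sum_{e}\mu_e(e\setminus S)\Big),
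\]
where $\mu_e$ belongs to an instance that contains the earlier shrunken edges. We measure how far a number is from being positive by the subadditive function $\phi(u)=|u|-\operatorname{Re}u$. Near the positive axis, the map $Y\mapsto\ee^{-Y}$ contracts $\phi$ by a factor of about $\ee$. Since $\phi(u)=2(\operatorname{Im}\sqrt u)^2$, this is a form of the square-root potential used for the hard-core model~\cite{LLY13}. Michelen and Perkins~\cite{MP23} used that potential in the complex plane to obtain the constant $\ee$ for repulsive pair interactions.

\subsubsection{Paying for shrunken edges}
The difficulty is that shrunken edges pile up, and arbitrary families of them do have zeros. Small edges were also the target of the amortized analysis in~\cite{BGGGS19}, which for large $k$ reaches $\Delta\le k$. Our device is a budget at each vertex. Whenever we keep a shrunken edge, we delete a small number of original edges at each of its vertices. Original edges are so rarely violated that this has a negligible effect. Once a vertex has lost all its original edges, it receives no further shrunken ones. The shrunken edges therefore stay sparse at every depth of the recursion.

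\subsubsection{Controlling the errors}
Some shrunken edges cannot be kept, because they are too likely to be violated or too concentrated on one vertex. We remove these by local operations. The error terms are again pinned instances, but for them we need only an upper bound on the modulus. One extremal argument gives this bound for all pinned instances at once.

\section{Preliminaries and notations}

\subsection{Complex product measures}
Let $V$ be finite and $\bm z\in\mathbb C^V$. We write $\E_{\bm z}$ for integration over $x\in\{0,1\}^V$ against the product measure that gives weight $z_v$ to $x_v=1$ and weight $1-z_v$ to $x_v=0$. For $S\subseteq V$ let $x_S=\prod_{v\in S}x_v$, and use the same notation for other vectors.

A \emph{family} is a finite multiset of subsets of $V$, called edges. We use $+$ and $-$ for multiset sum and difference. For a family $I$ put
\[
Z(I)=\E_{\bm z}\prod_{g\in I}(1-x_g),\qquad I/S=\{g\setminus S:g\in I\},\qquad \mu_I(S)=\frac{z_S\,Z(I/S)}{Z(I)},
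\]
the last when $Z(I)\ne0$. Note that $Z(I)=0$ if $\emptyset\in I$. We have
\begin{equation}\label{eq:add}
Z(I+g)=Z(I)-z_gZ(I/g),
\end{equation}
which equals $Z(I)(1-\mu_I(g))$ when $Z(I)\neq0$. Let $R=\{g_1,\dots,g_r\}\subseteq I$ and $I_j=I-R+g_1+\dots+g_{j-1}$. Repeated use of~\eqref{eq:add} gives
\begin{equation}\label{eq:tele}
Z(I/S)=Z\big((I-R)/S\big)-\sum_{j=1}^r z_{g_j\setminus S}\,Z\big(I_j/(S\cup g_j)\big).
\end{equation}

\subsection{Distance from positivity}
Let $\phi(u)=|u|-\operatorname{Re}u$. Then $0\le\phi(u)\le2|u|$ and $\phi(u+u')\le\phi(u)+\phi(u')$, and $\phi(tu)=t\phi(u)$ for $t\ge0$.

\begin{lemma}\label{lem:phi}
For every $Y\in\mathbb C$ we have $\phi(\ee^{-Y})\le\ee^{\phi(Y)/2-1}\phi(Y)$.
\end{lemma}
\begin{proof}
Let $u=\operatorname{Re}Y+\phi(Y)/2$. Then $(\operatorname{Im}Y)^2=|Y|^2-(\operatorname{Re}Y)^2=2u\,\phi(Y)$. Hence
\[
\phi(\ee^{-Y})=\ee^{-\operatorname{Re}Y}(1-\cos\operatorname{Im}Y)\le\tfrac12\ee^{-\operatorname{Re}Y}(\operatorname{Im}Y)^2=u\ee^{-u}\,\ee^{\phi(Y)/2}\phi(Y),
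\]
and $u\ee^{-u}\le1/\ee$.
\end{proof}

\section{A criterion for zero-freeness}\label{sec:criterion}

In Sections~\ref{sec:criterion}--\ref{sec:marginal}, $\Delta$ is a large integer and
\[
L=\Delta^{1/250},\qquad\eps=\Delta^{-3/2},\qquad\theta_1=L^{12}/\Delta,\qquad\theta_2=L^{43}/\Delta,\qquad\delta=L^{-10}.
\]
All constants in $O(\cdot)$ are absolute. A term $o(1)$ tends to $0$ as $\Delta\to\infty$ with $c$ fixed, uniformly in all other data. We write $t_+=\max\{t,0\}$.

Given $\bm p\in(0,1]^V$, call $S\subseteq V$ \emph{light} if $|S|\le2L$ and $p_S\le\theta_1$. Light sets are nonempty.

\begin{theorem}\label{thm:criterion}
Let $c\in(0,\ee)$ and let $\Delta$ be sufficiently large in terms of $c$. Let $(V,\cE)$ be a hypergraph of maximum degree at most $\Delta$. Suppose that $\bm p\in(0,1]^V$ and $\bm z\in\mathbb C^V$ satisfy:
\begin{enumerate}
\item[(a)] $|e|\le2L$ and $p_e\le9\Delta^{-2}$ for every $e\in\cE$;
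\item[(b)] $\sum_{e\in\cE:\,e\cap S\ne\emptyset}\sqrt{p_{e\cup S}}\le c$ for every light set $S$;
\item[(c)] $|z_v-p_v|\le4\eps$ and $|z_v|\le(1+4\eps)p_v$ for every $v\in V$.
\end{enumerate}
Then $Z(\cE)\ne0$.
\end{theorem}

By (c), every set with $|S|\le2L$ satisfies
\begin{equation}\label{eq:zp}
|z_S|\le(1+o(1))p_S\qquad\text{and}\qquad|z_S-p_S|=O(\min\{p_S,L\eps\}).
\end{equation}

We prove the theorem for the following larger class of instances. Let $m=\lceil\Delta/L^{19}\rceil$.

\begin{definition}[admissible instance]
An \emph{admissible instance} $G$ is a family made of a subset of $\cE$, called the \emph{original} edges, and a multiset of light sets, called the \emph{stored} edges, such that
\begin{equation}\label{eq:budget}
s_G(v)\le2L^{50}\qquad\text{and}\qquad d_G(v)\le\big(\Delta-m\,s_G(v)\big)_+\qquad\text{for all }v\in V.
\end{equation}
Here $d_G(v)$ and $s_G(v)$ are the numbers of original and stored edges that contain $v$. A vertex is \emph{saturated} if $s_G(v)>L^{19}$.
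\end{definition}

There are finitely many admissible instances, and $\cE$ is one of them. All their edges are light, and deleting edges preserves admissibility. By~\eqref{eq:budget}, a saturated vertex lies in no original edge. Put
\[
w(S)=\sqrt{p_S/\Delta}.
\]

\begin{condition}[marginal bounds]\label{cond}
For every admissible $G$ we have $Z(G)\ne0$, and every light set $S$ satisfies
\begin{equation}\label{eq:cond}
|\mu_G(S)|\le2p_S\qquad\text{and}\qquad\phi(\mu_G(S))\le\delta\,w(S).
\end{equation}
\end{condition}

\begin{lemma}[Self-improvement]\label{lem:boot}
Under the hypotheses of Theorem~\ref{thm:criterion}, if Condition~\ref{cond} holds, then it holds with both inequalities in~\eqref{eq:cond} strict.
\end{lemma}

Sections~\ref{sec:reduce} and~\ref{sec:marginal} are devoted to the proof of this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $t\in[0,1]$ the vector $\bm p+t(\bm z-\bm p)$ satisfies (c). The admissible instances and light sets do not depend on $t$. Let $T$ be the set of $t$ for which Condition~\ref{cond} holds at this vector.

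At $t=0$ we have a probability measure. Every light set contains a vertex with $p_v<1$, so $Z(G)>0$. Also $0\le Z(G/S)\le Z(G)$, so $0\le\mu_G(S)\le p_S$. Hence $0\in T$.

On $T$, equation~\eqref{eq:add} gives $|Z(G)|\ge(1-2\theta_1)^{|G|}$. So $Z(G)\neq0$ on the closure of $T$, and $T$ is closed by continuity. The condition consists of finitely many inequalities, so Lemma~\ref{lem:boot} shows that $T$ is open in $[0,1]$. Thus $1\in T$.
\end{proof}

\section{Lee-Yang and Fisher zeros of the hypergraph independence polynomial}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By increasing $\lambda$ we may assume that~\eqref{eq:main} is an equality. Following~\cite{LWYY25}, we encode each edge weight by an auxiliary vertex. Add a new vertex $v_e$ to each edge $e$, and let $\cE'$ be the resulting set of edges. Their size is $k+1\le2L$. Put $z_v=\lambda_v/(1+\lambda_v)$ for $v\in V$, and $z_{v_e}=1-\beta_e$. Integrating out the auxiliary vertices gives
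\[
Z_H(\bm\lambda,\bm\beta)=Z(\cE')\prod_{v\in V}(1+\lambda_v).
\]
The product is nonzero, so it suffices to show $Z(\cE')\ne0$. A vertex with $z_v=0$ can be deleted together with its edges without changing $Z(\cE')$. For the remaining vertices put $p_v=\min\{1,|z_v|\}$.

Every $z_v$ lies within $2\eps$ of $[0,1]$, which gives (c). For $v\in V$ we have $p_v\le q:=\frac{\lambda}{1+\lambda}+2\eps$. Since $\frac\lambda{1+\lambda}\ge c/\Delta$,
\[
\Delta q^{k/2}\le c\,(1+2\eps\Delta/c)^{k/2}=c+o(1).
\]
As $p_e\le q^k$, this gives (a).

For (b), let $S$ be light and $\ell=|S\cap V|$. At most $2L$ edges meet $S$ only in their auxiliary vertex, and they contribute $O(L/\Delta)$. Every other edge $e$ meeting $S$ has $j_e=|e\cap S\cap V|\in[1,\ell]$ and $p_{e\cup S}\le p_Sq^{k-j_e}$. Moreover $\sum_ej_e\le\Delta\ell$. The function $j\mapsto q^{-j/2}/j$ is log-convex, so its maximum on $[1,\ell]$ is attained at an endpoint. These edges therefore contribute at most
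\[
\sqrt{p_S}\,q^{k/2}\cdot\Delta\ell\max_{1\le j\le\ell}\frac{q^{-j/2}}{j}
=\Delta q^{k/2}\max\left\{\sqrt{p_S/q^{\ell}},\ \ell\sqrt{p_S/q}\right\}.
\]
The first entry of the maximum is at most $1$. If $\ell=1$, the second entry equals the first. If $\ell\ge2$, then $p_S\le q^2$, and the second entry is at most $\ell p_S^{1/4}\le2L\theta_1^{1/4}<1$. So (b) holds with $(c+\ee)/2$ in place of $c$, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Reduction from pinned instances to admissible instances}\label{sec:reduce}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:criterion} and Condition~\ref{cond}.

The \emph{mass} of a family $R$ is $p(R)=\sum_{g\in R}p_g$. In an admissible instance $G$, the edges containing a vertex $v$ have mass at most
\begin{equation}\label{eq:mass}
\frac9\Delta+s_G(v)\theta_1=\begin{cases}O(L^{62}/\Delta)&\text{always},\\ O(L^{31}/\Delta)&\text{if $v$ is not saturated.}\end{cases}
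\end{equation}
If $G'\subseteq G$ and $p(G-G')\le1$, then~\eqref{eq:add} and~\eqref{eq:cond} give
\begin{equation}\label{eq:ratio}
Z(G')/Z(G)=1+O\big(p(G-G')\big).
\end{equation}

\subsection{States and their potential}

\begin{definition}[state]
A \emph{state} is a pair $(G,F)$, where $G$ is admissible and $F$ is any family of nonempty sets of size at most $2L$. The edges of $F$ are called \emph{pending}, and $n_F(v)$ is the number of them that contain $v$. The state is \emph{terminal} if $G+F$ is admissible when the pending edges are regarded as stored.
\end{definition}

Let
\[
a=L^{-3}/\Delta,\qquad b=L^{78}/\Delta,\qquad h=L^{16}/\Delta^2,
\]
and note that $mh\le2a$. The \emph{debt} of a vertex $v$ is the integer
\[
\operatorname{debt}(v)=\Big(d_G(v)-\big(\Delta-m\,s_G(v)-m\,n_F(v)\big)_+\Big)_+ .
\]
This is the number of original edges at $v$ that must be deleted before the pending edges can be stored. The \emph{potential} of the state is
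\[
\Psi(G,F)=a\sum_{v\text{ unsaturated}}n_F(v)+b\sum_{v\text{ saturated}}n_F(v)+h\sum_v\operatorname{debt}(v).
\]
We have $\Psi(G,\emptyset)=0$ and $\Psi(G,F)\ge a|F|$. The potential does not increase when an edge of any kind is deleted, or when a pending edge is replaced by a nonempty subset. Define
\[
X(G,F)=\frac{Z(G+F)}{Z(G)},\qquad M=\max_{(G,F)}|X(G,F)|\,\ee^{-\Psi(G,F)},\qquad B(G,F)=M\ee^{\Psi(G,F)}|Z(G)|.
\]
The maximum exists, because $X$ takes finitely many values and $\Psi\ge a|F|$. Taking $F=\emptyset$ shows $M\ge1$. By definition, $|Z(G+F)|\le B(G,F)$. We do not assume any upper bound on $M$ in this section.

A \emph{minor} of $(G,F)$ is a state $(G',F')$ such that $G'\subseteq G$, $p(G-G')\le1$, and $F'$ is obtained from $F$ by deleting and shrinking edges. By~\eqref{eq:ratio}, every minor satisfies $B(G',F')=O(B(G,F))$.

\subsection{Local operations}
In the next four lemmas, $(G,F)$ is any state and $B=B(G,F)$. For $U\subseteq V$, let $G_U$ consist of the edges of $G$ that are disjoint from $U$.

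\begin{lemma}[pinning]\label{lem:pin}
Let $|S|\le4L$ and $F'=(F+G-G_S)/S$, so that $(G+F)/S=G_S+F'$. Either $\emptyset\in F'$, or $(G_S,F')$ is a state with
\[
\Psi(G_S,F')\le\Psi(G,F)+O(1/L)\qquad\text{and}\qquad B(G_S,F')=O(B).
\]
In both cases $Z((G+F)/S)=O(B)$.
\end{lemma}
\begin{proof}
Suppose $\emptyset\notin F'$. By~\eqref{eq:mass}, $(G_S,F/S)$ is a minor. We add the other edges of $F'$ to it. Each new incidence raises one debt by at most $m$.

There are $O(L\Delta)$ original edges meeting $S$. Their vertices are unsaturated, so they add $O(L^2\Delta(a+mh))=O(1/L)$ to the potential. There are $O(L^{51})$ stored edges meeting $S$, and they add $O(L^{52}(b+mh))=O(L^{130}/\Delta)$.
\end{proof}

\begin{lemma}[deletion]\label{lem:delete}
Let $R\subseteq G+F$ with $p(R)\le1$, and let $|S|\le2L$. Then
\[
Z\big((G+F)/S\big)=Z\big((G+F-R)/S\big)+O\big(p(R/S)\big)B .
\]
\end{lemma}
\begin{proof}
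Use~\eqref{eq:tele} with $I=G+F$. Each $I_j$ comes from a minor, so $Z(I_j/(S\cup g_j))=O(B)$ by Lemma~\ref{lem:pin}. Now apply~\eqref{eq:zp}.
\end{proof}

\begin{lemma}[resampling]\label{lem:resample}
Let $|U|\le L^{60}$. Let $\sigma\subseteq U$ contain each $v\in U$ independently with probability $p_v$, and put $F^\sigma=\{f\setminus U:f\in F,\ f\cap U\subseteq\sigma\}$. Then
\[
Z(G+F)=\E_\sigma Z(G_U+F^\sigma)+O\big(p(G-G_U)+|U|\eps\big)B .
\]
For each $\sigma$, either $\emptyset\in F^\sigma$ or $(G_U,F^\sigma)$ is a minor. In particular $Z(G_U+F^\sigma)=O(B)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:mass} we have $p(G-G_U)\le1$, which gives the last two sentences. Delete $G-G_U$ by Lemma~\ref{lem:delete}, with $S=\emptyset$. Summing over the values of $x$ on $U$ gives
\[
Z(G_U+F)=\sum_{\sigma\subseteq U}z_\sigma\prod_{v\in U\setminus\sigma}(1-z_v)\;Z(G_U+F^\sigma).
\]
By (c), the $\ell_1$-distance between these coefficients and the law of $\sigma$ is at most $(1+8\eps)^{|U|}-1=O(|U|\eps)$.
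\end{proof}

Resampling a pending edge $f$ gains a factor $1-p_f$. This outweighs the error when $p_f>\theta_2$. Edges with $p_f\le\theta_1$ are light and may be stored. The next lemma covers the range in between. There the gain $\gamma$ can be much smaller than $p_f$, since other edges may already make $f$ almost redundant. The lemma shows that the main error term then shrinks in the same proportion.

\begin{lemma}[removal]\label{lem:remove}
Suppose that $n_F(v)\le L^{50}$ for all $v$, and that $p_g\le\theta_2$ for all $g\in F$. Let $f\in F$ have $p_f>\theta_1$. Then there is $\gamma\in[0,p_f]$ such that
\[
Z(G+F)=(1-\gamma)Z(G+F-f)+O\big(L^{-11}\gamma+L^{-16}a\big)B .
\]
\end{lemma}
\begin{proof}
Let $I=G+F-f$. Split the edges of $I$ that meet $f$ into the family $A=\{e_1,\dots,e_r\}$ of original edges and the family $N$ of stored and pending edges. Let $U$ be the union of $f$ and the edges of $N$, so that $|U|=O(L^{52})$. The edges of $I$ at any one vertex have mass $O(L^{50}\theta_2)$. Hence the edges of $I$ that meet $U$ have mass $O(\xi)$, where $\xi=L^{145}/\Delta$. Also $|U|\eps=O(\xi)$.

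Let $\rho$ be the probability that the random set $\sigma\subseteq U$ of Lemma~\ref{lem:resample} contains no edge of $N/f$. Put $\gamma=\rho p_f$. By~\eqref{eq:tele} with $R=A$,
\begin{equation}\label{eq:remove}
z_fZ(I/f)=z_fZ\big((I-A)/f\big)-\sum_{j=1}^rz_{f\cup e_j}Z\big(I_j/(f\cup e_j)\big).
\end{equation}

\emph{The first term.} Let $J$ consist of the edges of $I$ that are disjoint from $U$. By Lemma~\ref{lem:delete}, we may delete from $I-A$ the edges that meet $U$ but not $f$. These edges are unchanged by pinning $f$, and what remains is $N+J$. Thus
\[
Z\big((I-A)/f\big)=Z(N/f)\,Z(J)+O(\xi)B .
\]
Here $Z(N/f)=\rho+O(|U|\eps)$, by the $\ell_1$-bound in the previous proof. Also $Z(J)=Z(I)+O(\xi)B$ by Lemma~\ref{lem:delete}, and $Z(I)=O(B)$. Hence
\begin{equation}\label{eq:first}
Z\big((I-A)/f\big)=\rho Z(I)+O(\xi)B .
\end{equation}

\emph{The other terms.} Each $I_j$ comes from a minor and contains $N$. By Lemma~\ref{lem:pin}, the family $I_j/(f\cup e_j)$ either contains $\emptyset$ or equals $G'+F'$ for a state with $B(G',F')=O(B)$. In the second case $F'\supseteq N/(f\cup e_j)$, because every edge of $N$ meets $f$.

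Apply Lemma~\ref{lem:resample} to $(G',F')$ and $U$. If $\sigma$ contains an edge of $N/f$, then it contains an edge of $N/(f\cup e_j)$, and the corresponding term is zero. The other outcomes have total probability $\rho$. Therefore, in both cases,
\begin{equation}\label{eq:other}
Z\big(I_j/(f\cup e_j)\big)=O(\rho+\xi)B .
\end{equation}

By (a) and $p_f>\theta_1$, we have $\sum_jp_{f\cup e_j}\le18L/\Delta\le18L^{-11}p_f$. By~\eqref{eq:zp}, $z_f=(1+O(L^{-11}))p_f$. Substituting~\eqref{eq:first} and~\eqref{eq:other} into~\eqref{eq:remove} gives
\[
z_fZ(I/f)=\gamma Z(I)+O\big(L^{-11}\gamma+p_f\xi\big)B .
\]
Finally, $p_f\xi\le L^{188}/\Delta^2\le L^{-16}a$. The lemma follows from~\eqref{eq:add}.
\end{proof}

\subsection{One step of the reduction}
For a family $F$ put
\[
w(F)=\sum_{f\in F}w(f)\qquad\text{and}\qquad W(F)=\sum_{f\in F}\min\{p_f,\theta_2\}.
\]

\begin{lemma}[reduction step]\label{lem:step}
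Let $(G,F)$ be a state that is not terminal. Then there are finitely many states $(G_i,F_i)$, weights $\pi_i\ge0$, and numbers $\gamma\in[0,1]$ and $t\in[h,1]$ such that:
\begin{enumerate}
\item[(i)] $\sum_i\pi_i\le1-\gamma$, and $\Psi(G_i,F_i)\le\Psi(G,F)-t$ for all $i$;
\item[(ii)] $\sum_i\pi_iw(F_i)\le w(F)$ and $\sum_i\pi_iW(F_i)\le W(F)-\gamma$;
\item[(iii)] $X(G,F)=\sum_i\pi_iX(G_i,F_i)+O\big(L^{-11}\gamma+L^{-16}t\big)M\ee^{\Psi(G,F)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
To \emph{resample $U$} means to take the states $(G_U,F^\sigma)$ with $\emptyset\notin F^\sigma$, each weighted by the probability of $\sigma$. By Lemma~\ref{lem:resample} and~\eqref{eq:ratio}, this gives the identity in (iii) with error $O(\kappa)M\ee^{\Psi(G,F)}$, where
\[
\kappa=p(G-G_U)+|U|\eps .
\]
A pending edge $g$ is retained in $F^\sigma$ with probability $p_{g\cap U}$, and then $p_g$ is replaced by $p_g/p_{g\cap U}$. So its expected contributions to $w$ and to $W$ do not increase.

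We use the first of the following cases that applies. The bounds on $\kappa$ come from~\eqref{eq:mass}.

\emph{Case 1: a saturated vertex $v$ lies in a pending edge.} Resample $\{v\}$, and take $\gamma=0$ and $t=b$. Then $\kappa=O(L^{62}/\Delta)=O(L^{-16}t)$.

\emph{Case 2: some vertex $v$ has $n_F(v)>L^{50}$.} Resample $\{v\}$, and take $\gamma=0$ and $t=L^{50}a$. The vertex is unsaturated, so $\kappa=O(L^{31}/\Delta)=O(L^{-16}t)$.

\emph{Case 3: some $f\in F$ has $p_f>\theta_2$.} Resample $f$, and take $\gamma=\theta_2$ and $t=a$. The outcome $\sigma=f$ has probability greater than $\gamma$ and is discarded. In all other outcomes $f$ disappears. This gives (i) and (ii). All vertices of $f$ are unsaturated, so $\kappa=O(L^{32}/\Delta)=O(L^{-11}\gamma)$.

\emph{Case 4: some $f\in F$ has $p_f>\theta_1$.} Now Lemma~\ref{lem:remove} applies. Take its $\gamma$, the single state $(G,F-f)$ with weight $1-\gamma$, and $t=a$.

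\emph{Case 5: none of the above.} All pending edges are light. Every vertex $v$ of a pending edge has $s_G(v)+n_F(v)\le L^{19}+L^{50}\le2L^{50}$. Since the state is not terminal, some vertex has positive debt. Let $e$ be an original edge of $G$ that contains it. Take the single state $(G-e,F)$ with weight $1$, and take $\gamma=0$ and $t=h$. By Lemma~\ref{lem:delete} and~\eqref{eq:ratio}, the error is $O(p_e)M\ee^{\Psi(G,F)}$, and $p_e\le9L^{-16}h$.
\end{proof}

\section{Bounding the marginal measures}\label{sec:marginal}

We first treat terminal states, where the recursion is exact.

\begin{lemma}\label{lem:terminal}
Every terminal state satisfies $|X(G,F)|\le\ee^{\Psi(G,F)}$. If in addition $\Psi(G,F)\le1$, then
\[
\phi(X(G,F))\le(\ee^{-1}+o(1))\,\delta\,w(F).
\]
\end{lemma}
\begin{proof}
Let $F=\{f_1,\dots,f_r\}$ and $u_j=\mu_{G+f_1+\dots+f_{j-1}}(f_j)$. These instances are admissible and the $f_j$ are light, so~\eqref{eq:cond} applies to each $u_j$. By~\eqref{eq:add}, $X(G,F)=\ee^{-Y}$ with
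\[
Y=-\sum_j\log(1-u_j)=\sum_j\big(u_j+O(p_{f_j}^2)\big).
\]
A light set $f$ satisfies $p_f^2\le(L^{28}/\Delta)\,\delta w(f)$ and $\delta w(f)\le a/L$. Hence
\[
\phi(Y)\le(1+o(1))\,\delta w(F)\le2\Psi(G,F)/L .
\]
The first claim follows from $-\operatorname{Re}Y\le\phi(Y)$. The second follows from Lemma~\ref{lem:phi}.
\end{proof}

\begin{lemma}[modulus bound]\label{lem:M}
We have $M=1$. Thus $|X(G,F)|\le\ee^{\Psi(G,F)}$ for every state.
\end{lemma}
\begin{proof}
Take a state that attains $M$. If it is not terminal, Lemma~\ref{lem:step} gives
\[
M\le M\Big((1-\gamma)\ee^{-t}+O(L^{-11})(\gamma+t)\Big).
\]
Since $0<\gamma+t\le2$, we have $(1-\gamma)\ee^{-t}\le\ee^{-\gamma-t}\le1-(\gamma+t)/3$. For large $\Delta$ the right-hand side above is then smaller than $M$, a contradiction. So the state is terminal, and $M\le1$ by Lemma~\ref{lem:terminal}.
\end{proof}

\begin{lemma}[positivity bound]\label{lem:pos}
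Every state with $\Psi(G,F)\le1$ satisfies
\[
\phi(X(G,F))\le(\ee^{-1}+o(1))\,\delta w(F)+C\big(L^{-11}\min\{1,W(F)\}+L^{-16}\Psi(G,F)\big),
\]
where $C$ is an absolute constant and the $o(1)$ is that of Lemma~\ref{lem:terminal}.
\end{lemma}
\begin{proof}
We use induction on $\lfloor\Psi(G,F)/h\rfloor$. Terminal states are covered by Lemma~\ref{lem:terminal}. They include all states with $\Psi<h$, since these have $F=\emptyset$. For any other state, Lemmas~\ref{lem:step} and~\ref{lem:M} give an absolute constant $C$ such that
\[
\phi(X(G,F))\le\sum_i\pi_i\phi(X(G_i,F_i))+C\big(L^{-11}\gamma+L^{-16}t\big).
\]
Apply the induction hypothesis, with this same $C$, to each $(G_i,F_i)$. By (i) and (ii) of Lemma~\ref{lem:step}, we have $\sum_i\pi_iw(F_i)\le w(F)$ and
\[
\gamma+\sum_i\pi_i\min\{1,W(F_i)\}\le\min\{1,W(F)\},\qquad t+\sum_i\pi_i\Psi(G_i,F_i)\le\Psi(G,F).
\]
This closes the induction.
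\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boot}]
Let $G$ be admissible and $S$ light, and put $F=(G-G_S)/S$. If $\emptyset\in F$, then $\mu_G(S)=0$ and both inequalities are strict. Otherwise Lemma~\ref{lem:pin}, applied to $(G,\emptyset)$, shows that $(G_S,F)$ is a state of potential $O(1/L)$. With $X=X(G_S,F)$, equations~\eqref{eq:mass} and~\eqref{eq:ratio} give
\begin{equation}\label{eq:mu}
\mu_G(S)=z_S\,\frac{Z(G_S)}{Z(G)}\,X=\big(1+O(L^{63}/\Delta)\big)z_SX .
\end{equation}
Lemma~\ref{lem:M} gives $|X|\le1+o(1)$. So $|\mu_G(S)|\le(1+o(1))p_S<2p_S$.

For the second inequality let $y=(\Delta p_S)^{-1/2}$. Then $w(S)=p_Sy$, and $y\ge L^{-6}$ because $S$ is light. An original edge $e$ meeting $S$ has $w(e\setminus S)=y\sqrt{p_{e\cup S}}$ and $p_{e\setminus S}\le p_e/p_S$. There are $O(L\Delta)$ such edges, and $O(L^{51})$ stored edges meeting $S$. By (a) and (b),
\[
w(F)\le cy+O(L^{51}\Delta^{-1/2})=(c+o(1))y,\qquad W(F)=O(Ly^2+L^{51}\theta_2)=O(Ly^2).
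\]
Use Lemma~\ref{lem:pos} together with $\min\{1,W\}\le\sqrt W$. Since $\delta=L^{-10}$ and $\delta y\ge L^{-16}$,
\[
\phi(X)\le\Big(\frac c\ee+o(1)\Big)\delta y+O\big(L^{-21/2}y+L^{-17}\big)=\Big(\frac c\ee+o(1)\Big)\delta y .
\]
By~\eqref{eq:zp}, $|z_S-p_S|=O(\sqrt{p_SL\eps})=o(\delta w(S))$. Also $L^{63}/\Delta=o(\delta y)$. So~\eqref{eq:mu} gives $\mu_G(S)=p_SX+o(\delta w(S))$. Therefore
\[
\phi(\mu_G(S))\le\Big(\frac c\ee+o(1)\Big)\delta w(S)<\delta w(S)
\]
when $\Delta$ is large in terms of $c$.
\end{proof}

\section{Optimality and algorithmic implications}

We use the block construction of~\cite{BGGGS19}. Given a graph $T$ on $n$ vertices, replace each vertex $u$ by a block $Q_u$ of new vertices, and each edge $uv$ by the hyperedge $Q_u\cup Q_v$. The resulting hypergraph $H=(V,\cE)$ has the same maximum degree as $T$. Put $z_v=\lambda_v/(1+\lambda_v)$, and suppose that $z_{Q_u}=\zeta\ne1$ for every block. Summing over the set of fully occupied blocks gives
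\begin{equation}\label{eq:block}
\Zly_H(\bm\lambda)=(1-\zeta)^n\,\Zly_T\Big(\frac\zeta{1-\zeta}\Big)\prod_{v\in V}(1+\lambda_v).
\end{equation}
Let $\zeta_c=\lambda_c(\Delta)/(1+\lambda_c(\Delta))$.

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Peters and Regts~\cite[Section 2]{PR19} proved that the zeros of the independence polynomials of trees of maximum degree at most $\Delta$ accumulate at $\lambda_c(\Delta)$. Choose such a tree $T$ with a zero $\zeta/(1-\zeta)$, where $\zeta$ is close to $\zeta_c$. Use blocks of sizes $\lceil k/2\rceil$ and $\lfloor k/2\rfloor$ on the two sides of its bipartition, so that $H\in\cH_{k,\Delta}$.

On a block of size $j$, put $z_v=\zeta^{1/j}$ (the principal root) and $\lambda_v=z_v/(1-z_v)$. Then $\Zly_H(\bm\lambda)=0$ by~\eqref{eq:block}. Since $\zeta_c^{1/j}\le\zeta_c^{1/\lceil k/2\rceil}\le\lambda/(1+\lambda)$, every $\lambda_v$ lies in $\cD_\eps(\lambda)$ once $\zeta$ is close enough to $\zeta_c$. For even $k$ all $\lambda_v$ are equal.
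\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
For (1), we may take $\Delta=\lfloor(\ee-\eta)(1+1/\lambda)^{k/2}\rfloor$. For large $k$ this exceeds $\max\{\Delta_0,k^{250}\}$, so Theorem~\ref{thm:main} gives the zero-free neighborhood.

The FPTAS is then standard~\cite{PR17,LSS19}. Suppose that a polynomial of degree at most $n$ has no zero in a fixed neighborhood of $[0,\lambda]$. By~\cite[Section 2.2]{Bar16}, its value at $\lambda$ can be computed with relative error $\alpha$, in polynomial time, from the first $j=O(\log(n/\alpha))$ Taylor coefficients of its logarithm at $0$. In the multivariate series $\log\Zly_H$, the support of every monomial induces a connected subhypergraph. If $H$ has $n$ vertices, the connected sets of size at most $j$ can be listed in time $n(k\Delta)^{O(j)}$. The contribution of each is found by inclusion--exclusion in time $2^{O(j)}$.

For (2), let $\zeta=(\lambda/(1+\lambda))^{k/2}\ge(\ee+\eta)/\Delta$. For large $k$ the degree $\Delta$ is large, so $\zeta>\zeta_c$. Theorem~\ref{thm:opt} rules out a zero-free neighborhood. With blocks of size $k/2$, identity~\eqref{eq:block} turns an FPRAS on $\cH_{k,\Delta}$ into one for graphs of maximum degree $\Delta$ at fugacity $\zeta/(1-\zeta)>\lambda_c(\Delta)$. By~\cite{SS14}, no such FPRAS exists unless $\mathbf{NP}=\mathbf{RP}$.
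\end{proof}

\appendix
\section{A zero-free region for all degrees}\label{app}

Here no shrunken edge is ever stored. The expansion below can be viewed as a single step of the $2$-tree expansion of~\cite{LWYZZ26}, carried out with complex weights.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Put $z_v=\lambda_v/(1+\lambda_v)$, $\eta=(k\Delta)^{-2}$ and $\tau=\tanh(\eta/2)$. The hypotheses give
\[
|z_e|\le\frac\eta6\le\frac\tau\ee\quad(e\in\cE),\qquad|z_v|+|1-z_v|\le\frac{1+\eps}{1-\eps}\le\ee^{\eta}\quad(v\in V).
\]
For $G\subseteq\cE$ and $U\subseteq V$, let $\chi_G=\prod_{e\in G}(1-x_e)$ and $\psi_G(U)=\eta\sum_{v\in U}(d_G(v)+1)$. We prove two claims by induction on $|G|$:
\begin{enumerate}
\item $Z(G)\ne0$, and $|Z(G)/Z(G-e)-1|\le\tau$ for every $e\in G$.
\item If $D$ is a function of $(x_v)_{v\in U}$ with $|D|\le1$, then $|\E_{\bm z}[D\chi_G]|\le\ee^{\psi_G(U)}|Z(G)|$.
\end{enumerate}
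If no edge of $G$ meets $U$, then the integral factorizes and $|\E_{\bm z}D|\le\ee^{\eta|U|}$, so (2) holds. In particular both claims hold for $G=\emptyset$.

Let $e\in G$ and $G'=G-e$, and let $G''$ consist of the edges of $G$ that are disjoint from $e$. Then
\[
\E_{\bm z}[D\chi_G]=\E_{\bm z}[D\chi_{G'}]-z_e\,\E_{\bm z}[D'\chi_{G''}],
\]
where $D'$ is $D\chi_{G'-G''}$ with the variables of $e$ set to $1$. The function $D'$ depends on $U$ and on at most $k(k-1)\Delta$ further vertices, each of degree at most $\Delta-1$ in $G''$. By (1) for smaller families, $|Z(G'')|\le(1-\tau)^{-k\Delta}|Z(G')|\le\ee^{\eta k\Delta}|Z(G')|$. Since $\eta(k(k-1)\Delta^2+k\Delta)\le1$, claim (2) for $G''$ gives
\[
\big|z_e\,\E_{\bm z}[D'\chi_{G''}]\big|\le\tau\,\ee^{\psi_{G'}(U)}|Z(G')| .
\]
Taking $D=1$ and $U=\emptyset$ proves (1). For (2), choose $e$ meeting $U$. Then
\[
|\E_{\bm z}[D\chi_G]|\le\frac{1+\tau}{1-\tau}\,\ee^{\psi_{G'}(U)}|Z(G)|=\ee^{\eta+\psi_{G'}(U)}|Z(G)|\le\ee^{\psi_G(U)}|Z(G)| .
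\]
This completes the induction. Hence $\Zly_H(\bm\lambda)=Z(\cE)\prod_v(1+\lambda_v)\ne0$.
\end{proof}

\end{document}
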